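# Uniqueness of tangent flows for mean curvature flow of embedded surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that tangent flows of a mean curvature flow of closed embedded surfaces in $\mathbb R^3$ are unique, with a logarithmic rate of convergence. This was known for compact, cylindrical and asymptotically conical tangent flows. We treat the remaining case, that of general shrinkers with cylindrical ends. The main step shows that such an end cannot be opened or capped off, even by a formal deformation.

## 1. Results

For $X\in\mathbb R^3$ put $w=|X|^2/4$ and $\tau=|X|^{-2}$. For a surface $M$ put
$$F(M)=\frac1{4\pi}\int_M e^{-w},\qquad \phi=\mathbf H+\tfrac12X^\perp,\qquad L=\Delta-\tfrac12X\cdot\nabla+|A|^2+\tfrac12 .$$
Integral norms use this Gaussian measure. A *shrinker* is a smooth properly embedded surface with $\phi=0$. Tangent flows are considered at negative times only.

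A shrinker has *regular ends* if it has finitely many ends $\mathcal E$, each of one of the following types as $\rho\to\infty$.

- *Conical:* $\rho^{-1}\mathcal E$ converges smoothly away from $0$ to the cone over a simple closed curve in $S^2$.
- *Cylindrical:* $\mathcal E-\rho\mathbf v$ converges smoothly to the cylinder of radius $\sqrt2$ about $\mathbb R\mathbf v$, for some $\mathbf v\in S^2$.

We also require these curves and points, the *links*, to be pairwise disjoint.

**Previous results.** Building on Ilmanen [I] and L. Wang [Wa], Bamler and Kleiner [BK, Theorems 1.1, 1.2, 1.10] proved that every tangent flow of a bounded almost regular flow in $\mathbb R^3$ is a multiplicity-one shrinker with regular ends. These flows are unit-regular Brakke flows. They include smooth flows of closed embedded surfaces, the innermost and outermost flows of such surfaces, and their nonfattening level set flows.

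Uniqueness was proved by Schulze [Sc] for compact shrinkers, by Colding and Minicozzi [CM2] for the cylinder, and by Chodosh and Schulze [CS] when all ends are conical. See [FH] for other models. To my knowledge, uniqueness in general was known only conditionally on Ilmanen's conjecture that the cylinder is the only shrinker with a cylindrical end [CS, §1.2]. We neither use nor prove that conjecture.

**Theorem A.** *Consider a unit-regular integral Brakke flow of surfaces in $\mathbb R^3$ with bounded area ratios. If one tangent flow at a point is a multiplicity-one shrinker $\Sigma$ with regular ends, then it is the only tangent flow there. For some $\theta_0(\Sigma)>0$, the rescaled flow $M_t$ converges to $\Sigma$ at rate $O(t^{-\theta_0})$ in every $C^k$ norm on compact sets.*

*In particular, all tangent flows of bounded almost regular flows in $\mathbb R^3$ are unique.*

**Theorem B.** *Among shrinkers of genus at most $g$ and area ratios at most $\Lambda$, the value of $F$ and the numbers of conical and of cylindrical ends are locally constant in the $C^\infty_{\rm loc}$ topology. Consequently $F$ takes finitely many values on this class, and its closed members have uniformly bounded diameter.*

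Finiteness of the set of values was known under rotational symmetry [MMM].

**Method.** We follow a scheme which goes back to Simon [Si]; compare the logarithmic rate obtained by Chan, Ma and Zhang [CMZ] for compact Ricci shrinkers. A Łojasiewicz inequality for the monotone functional gives a rate $|\log\lambda|^{-\theta_0}$ at scale $\lambda$, and a spectral gap controls the remaining modes.

The difficulty is that each cylindrical end carries a parameter $a_j$ in which the reduced functional is only a formal series. Positive $a_j$ opens the end into a thin cone, and negative $a_j$ caps it off. We continue the end around the tip of the cap in the complex domain, on either side. A formal family of shrinkers with $a\ne0$ would force the two resulting Gaussian areas to agree very closely. They do not, because the asymptotic series of the bowl soliton diverges.

We borrow complex scaling from Aguilar and Combes, the idea of an obstruction beyond all orders from Kruskal and Segur, and the extension step from [CM2]. Section 4.1 adapts Tougeron's treatment of Gevrey series and of degenerate implicit equations.

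## 2. Solving the equation on the ends

### 2.1. Cylindrical ends and contours

Let $(\psi,\theta)$ be polar coordinates on $S^2$ about the axis. Put $q=1-\cos\psi$ and $S=q(2-q)$. A bar denotes the average in $\theta$. A graph $q(\tau,\theta)$ has Gaussian area
$$\int e^{-w}\bar\ell\,dw,\qquad \ell^2=S+q_\theta^2/S+4\tau^2q_\tau^2 .$$
Its Euler–Lagrange equation is
$$\mathcal M:=\ell\,(1+4\tau^2\partial_\tau)\frac{q_\tau}{\ell}+\ell\,\partial_\theta\frac{q_\theta}{S\ell}-(1-q)\Big(1-\frac{q_\theta^2}{S^2}\Big)=0. \tag{1}$$

Fix a small absolute constant $\delta_0$, and let $0<\tau_1\le\delta_0$. For $\alpha\in\mathbb C$ put
$$q_0=\tau+\alpha,\quad q=q_0(1+v),\quad s=\log\frac{q_0(\tau_1)}{q_0},\quad r=\operatorname{Re}s,\quad \varepsilon=\frac{4\tau^2}{q_0}.$$
Then $ds=\varepsilon\,dw$, $\varepsilon_s=\varepsilon-8\tau$ and $q_\tau=1+v-v_s$. Substitution gives
$$\mathcal M=\varepsilon v_{ss}-v_s+\tfrac12v_{\theta\theta}+v+\mathcal R. \tag{2}$$
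Here $\mathcal R$ is a convergent power series in $\varepsilon,\tau,q_0$ and the jet $(v,v_\theta,v_{\theta\theta},v_s,\varepsilon v_{s\theta},\varepsilon v_{ss})$. Each term contains one of $\varepsilon,\tau,q_0$ or is at least quadratic in the jet.

Given an endpoint $\tau_e$, write $q_e=\tau_e+\alpha$ and $\varepsilon_e=4\tau_e^2/q_e$. Let $\Omega$ be the set of $(\tau_e,\alpha)\in\mathbb C^2$ with
$$|\tau_e|<10^{-4}\tau_1,\quad|\arg\tau_e|<\tfrac\pi8,\quad|\alpha|<2|\tau_e|,\quad|\arg q_e|<\tfrac{9\pi}{16},\quad|\varepsilon_e|<\delta_0 .$$
Join $\tau_e$ to $\tau_1$ by a smooth contour depending continuously on these parameters. It starts with a segment of length $10|\tau_e|$ in direction $\frac16\arg q_e$. It then returns to the real axis before $40|\tau_e|$, with direction within $\pi/8$ of the positive axis, and stays there. For real parameters it is real.

On the first segment $\arg q_0$ moves toward the direction of the segment, and afterwards $|\arg q_0|\le\pi/4$. Orienting the contour from $\tau_1$ to $\tau_e$, we obtain
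$$|\arg ds|\le\tfrac{15\pi}{32},\qquad|\arg dw|\le\tfrac{3\pi}8 . \tag{3}$$
Thus $r\in[0,r_e]$ parametrizes it. Since $|\tau|\ge|\tau_e|$,
$$|\tau|+|q_0|+|\varepsilon_s|\le C|\varepsilon|,\qquad|\varepsilon|\asymp\tau_1e^{-r}+|\varepsilon_e|e^{r-r_e}. \tag{4}$$
The estimates below also hold on initial parts of the contour, and on perturbed contours satisfying (3) with slightly larger constants. We also allow the infinite contour $\alpha=0$, $0<\tau\le\tau_1$. There, growth at most $e^{0.1r}$ replaces the conditions at $r_e$.

### 2.2. A linear estimate

Write $f_k$ for the Fourier coefficients in $\theta$. Let $\Pi_0,\Pi_1,\Pi_2$ project onto $k=0$, $|k|=1$ and $|k|\ge2$, and let $\Pi_\perp=\Pi_1+\Pi_2$. We use the algebra norms
$$|f|_r=\sum_k\sup_{|r'-r|\le1}|f_k(r')| .$$
Let $[v]_r$ be the sum of these norms of $v,v_\theta,v_{\theta\theta},v_s,|\varepsilon|^{1/2}v_{s\theta},\varepsilon v_{ss}$. On the circle put $\|h\|=\sum(1+k^2)|h_k|$.

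Set $\kappa=k^2/2-1$ and $\mu=\frac12(1+\sqrt{1+4\varepsilon\kappa})$. Define $\mathcal P$ on the $k$th mode by
$$\mathcal P=(\varepsilon\partial_s-\mu)(\partial_s+\kappa/\mu)=\varepsilon\partial_s^2-\partial_s-\kappa+\varepsilon(\kappa/\mu)_s ,$$
and put $G_k=\mu\,\partial_sv_k+\kappa v_k$. Finally let
$$\mathsf K_0(\rho)=\min(e^{\rho},e^{-2\rho}),\quad\mathsf K_1(\rho)=\min(e^{0.45\rho},e^{-2\rho}),\quad\mathsf K_2(\rho)=\min(e^{2\rho},e^{-0.95\rho}).$$

**Lemma 1.** *Prescribe all $G_k(r_e)$, the values $v_k(r_e)$ for $|k|\le1$, and $\Pi_2v(0)$. Let $b_i$ be the sum of the moduli of the data at $r_e$ in the modes of $\Pi_i$. Then $\mathcal Pv=f$ has a unique solution, and*
$$[\Pi_iv]_r\le C\int\mathsf K_i(r-r')|\Pi_if|_{r'}dr'+Cb_i\mathsf K_i(r-r_e)+C\delta_{i2}e^{-0.95r}\|\Pi_2v(0)\| .$$
*The contribution of $G_0(r_e)$ is at most $C|G_0(r_e)|(\mathbf 1_{r\ge r_e-2}+|\varepsilon_e|e^{r-r_e})$.*

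*Proof.* We have $\arg\varepsilon=\arg ds-\arg dw$. For $\kappa>0$, $\arg\mu$ lies between $0$ and $\frac12\arg\varepsilon$. For $\kappa<0$, $\mu=1+O(\varepsilon)$. By (3), both $\mu\,dw$ and $ds/\mu$ therefore have real part comparable to their modulus. Also
$$|\mu|\asymp1+|\varepsilon\kappa|^{1/2},\qquad|\mu_w/\mu|\le C|\varepsilon_s|,\qquad|\varepsilon(\kappa/\mu)_s|\le C|\varepsilon_s\kappa| .$$
The equation is the pair
$$\partial_wG_k=(\mu+\mu_w/\mu)G_k+\mu f_k,\qquad\partial_s(\kappa v_k)=(\kappa/\mu)(G_k-\kappa v_k).$$

Integrate the first equation backward. Its kernel has bounded mass and decays in $r$ at rate at least $c/|\varepsilon|$. For $|k|\ge2$ integrate the second forward. Its kernel has bounded mass and decays at rate at least $0.95$, since either $\mu$ is close to $1$ or $|\kappa/\mu|$ is large. For $|k|\le1$ integrate it backward. The rate is at least $0.45$ for $|k|=1$. For $k=0$ the kernel is $O(e^{r-r'})$, because $\int|\varepsilon|dr\le C$.

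This bounds $G_k$, $\kappa v_k$ and $\mu\,\partial_sv_k$, and the equation then bounds $\varepsilon\partial_s^2v_k$. Split the integrals into unit intervals and sum over $k$. For the last assertion, note that the homogeneous solution has $\int|G_0|dr\le C|\varepsilon_eG_0(r_e)|$. ∎

### 2.3. The nonlinear problem

Write $\mathcal M=\mathcal Pv-\mathcal N(v)$. Then $|\mathcal N(0)|_r\le C|\varepsilon|$. At a $\theta$-independent function, $\mathcal N$ is $\theta$-independent and its derivative preserves Fourier modes. Hence, for small $v,\tilde v$ and $D=v-\tilde v$,
$$|\Pi_i(\mathcal N(v)-\mathcal N(\tilde v))|_r\le C\mathsf n_r[\Pi_iD]_r+C\mathsf n_r^\perp[D]_r, \tag{5}$$
where $\mathsf n_r=|\varepsilon|+[v]_r+[\tilde v]_r$ and $\mathsf n^\perp_r=[\Pi_\perp v]_r+[\Pi_\perp\tilde v]_r$.

**Lemma 2.** *Let $(\tau_e,\alpha)\in\Omega$, $|p|<1$, $h=\Pi_2h$ and $\|h\|<\delta_0$. Equation (1) has a unique small solution $v$ with $\Pi_2q(\tau_1)=\tau_1h$ and, at $\tau_e$,*
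$$v_k=0\ \ (|k|\le1),\qquad G_k=0\ \ (k\neq0),\qquad\bar q_\tau=1+p\varepsilon_e .$$
*Let $v^\circ$ be the $\theta$-independent solution for $h=0$. With absolute constants,*
$$\begin{gathered}[\Pi_\perp v]_r\le C\delta_0e^{-0.9r},\qquad[\Pi_1v]_r+[\Pi_0v-v^\circ]_r\le C\delta_0e^{-1.8r},\\ [v^\circ]_r\le C\big(\tau_1e^{-r}+|\varepsilon_e|e^{0.9(r-r_e)}\big).\end{gathered} \tag{6}$$
*The restriction of $q$ to the real part of the contour, the values of $q,q_\theta,q_\tau$ at $\tau_e$, and $\int e^{-w}\bar\ell\,dw$ are holomorphic in $(h,\alpha,\tau_e,p)$.*

*Proof.* Lemma 1 and (5) give a contraction on $\{\sup_r[v]_r\le C\delta_0\}$. Repeat this estimate with the weights in (6), each of which the relevant kernel preserves up to a constant. For $\Pi_\perp v$ and then $\Pi_1v$, use (5) with $\tilde v=\Pi_0v$. For $\Pi_0v-v^\circ$, use $\tilde v=v^\circ$. In the last two cases the source is $O([\Pi_\perp v]_r^2)$. For $v^\circ$ the source is bounded by (4).

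Parametrize contours $\Gamma$ on a fixed interval. The integral formulas, and hence the fixed point, are holomorphic in the data and in $\Gamma\in C^1$. The listed quantities are invariant under reparametrization. So their derivative in a direction $\varphi\Gamma'$ vanishes when $\varphi$ is real and vanishes at the endpoint and on the initial real segment. By complex linearity it vanishes for complex $\varphi$ too. They are therefore unchanged by deforming $\Gamma$ with fixed endpoint, and are holomorphic functions of $\tau_e$. ∎

On the infinite contour the same proof gives $v^\infty(h)$, with $[v^\infty]_r\le C\delta_0e^{-0.9r}$.

Every cylindrical end of a shrinker is of this form, with $h\to0$ as $\tau_1\to0$. Indeed, its radius $\varrho(z,\theta)$ in cylindrical coordinates tends smoothly to $\sqrt2$. The shrinker equation then gives $z\varrho_z\to0$ smoothly. Hence $[v]_r\to0$, and uniqueness applies.

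From now on constants may depend on $\tau_1$. In particular $[v]_r\le C|\varepsilon|^{0.9}$. Let $E(h,\alpha,\tau_e,p)$ and $E_\infty(h)$ denote the restrictions of the solutions $q$ to $[\tau_1/2,\tau_1]$, measured in $C^2$.

**Lemma 3.** *Let $40|\tau_e|\le\tau_*\le1000|\tau_e|$, with $\tau_*$ real and small.*

1. *The linearization of (1) at the infinite solution has a solution $J(h)=1+O(\tau^{0.9})$, holomorphic in $h$, with $\Pi_2J(\tau_1)=0$. We have*
$$E=E_\infty(h)+\alpha J(h)+O(\tau_*^{1.3}),$$
*and $[v-v^\infty]_r\le C\tau_*^{0.9}$ on $[\tau_*,\tau_1]$.*

2. *Put $U(\alpha,\tau_e,p)=(\tau_*+\alpha)v^\circ(\tau_*)=O(\tau_*^{1.9})$. For some $\alpha_*=\alpha+U+O(\tau_*^{2.8})$,*
$$E(h,\alpha,\tau_e,p)=E(h,\alpha_*,\tau_*,0)+O(\tau_*^{2.1}).$$

3. *If $|p|\le\frac34$ and $\tau_e$ can move by $c|q_e|$ without leaving $\Omega$, then $|q_e\partial_{\tau_e}U|+|\partial_pU|\le C(c)\tau_*^2$.*

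*Proof.* Let $r_*$ correspond to $\tau_*$, so that $e^{-r_*}\asymp\tau_*$.

(1) Express $\mathcal M$ through the jet formed with $\alpha=0$. It is holomorphic in this jet, $\tau$ and $\alpha/\tau$, and it vanishes when the jet and $\tau$ vanish. Thus $\partial_\alpha\mathcal M(v^\infty)=O(e^{0.1r})$ at $\alpha=0$. Lemma 1 gives $\dot v$ with
$$D\mathcal M(v^\infty)\dot v=-\partial_\alpha\mathcal M(v^\infty),\qquad \Pi_2\dot v(0)=-h/\tau_1,\qquad[\dot v]_r\le Ce^{0.1r}.$$
Set $J=1+v^\infty+\tau\dot v$.

By Taylor's formula, $v^\infty+\alpha\dot v$ solves the equation on $[0,r_*]$ with error $O(|\alpha|^2e^{1.1r})$, and the condition at $\tau_1$ with error $O(|\alpha|^2)$. Both it and $v$ are $O(\tau_*^{0.9})$ near $r_*$. Lemma 1 with weight $e^{0.4r}$ bounds their difference by $C\tau_*^{1.3}e^{0.4r}$.

(2) Take $\alpha_*=\bar q(\tau_*)-\tau_*$. Its expansion follows from (6). On $[\tau_*,\tau_1]$ rewrite $q$ relative to $\tau+\alpha_*$. This changes $v$ by $O(\tau_*^{1.9}/\tau)$, so we retain $\int\mathsf n_rdr\le C\delta_0$ and the bounds on $\Pi_\perp v$ and $\Pi_1v$.

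Let $D$ be the difference from the solution with data $(h,\alpha_*,\tau_*,0)$. Then $\Pi_2D(0)=0$ and $D_0(r_*)=0$, and $[D]_r\le C_1\tau_*^{0.9}$ for $r\ge r_*-2$. Let $\mathsf m$ be least such that
$$[\Pi_0D]_r\le\mathsf me^r+C_1\tau_*^{0.9}\mathbf 1_{r\ge r_*-2},\quad[\Pi_1D]_r\le\mathsf me^{0.4r},\quad[\Pi_2D]_r\le\mathsf me^{1.2r}.$$
Insert these bounds in (5) and Lemma 1. The contributions to $\mathsf m$ are as follows.

- The terms containing $\mathsf m$ contribute $C\delta_0\mathsf m$, with $C$ absolute. For the zero mode use $\int\mathsf n_rdr\le C\delta_0$. For the couplings use $\mathsf n^\perp_re^{1.2r}\le C\delta_0e^{0.3r}$.
- The endpoint data in $\Pi_0,\Pi_1,\Pi_2$ contribute $O(\tau_*^{2.9})$, $O(\tau_*^{2.2})$ and $O(\tau_*^{2.1})$. The first bound uses the last assertion of Lemma 1.
- The indicator term produces a source $O(\tau_*^{1.8})$ near $r_*$, which contributes $O(\tau_*^{2.2})$.

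Thus $\mathsf m\le C\tau_*^{2.1}$.

(3) Vary $p$, and vary $\tau_e$ by a small multiple of $|q_e|$, keeping the contour fixed for $r\le r_e-1$. By (6), the difference of two such solutions $v^\circ$ is $O(|\varepsilon_e|)$ at $r_e-1$. The zero-mode estimate just used bounds it by $C|\varepsilon_e|e^{r-r_e}$. So $U$ oscillates by $O(|q_e\varepsilon_e|)=O(\tau_*^2)$. Apply Cauchy's estimates. ∎

### 2.4. Conical ends

Use Fermi coordinates $dq^2+\mathsf g(\theta,q)^2d\theta^2$ about the link. The function $\mathsf g$ is analytic in $q$, and now $\ell^2=\mathsf g^2+q_\theta^2+4\tau^2\mathsf g^2q_\tau^2$. The equation is
$$(1+4\tau^2\partial_\tau)(\mathsf g^2q_\tau/\ell)+\partial_\theta(q_\theta/\ell)-\mathsf g\mathsf g_q(1+4\tau^2q_\tau^2)/\ell=0 .$$
The given end is a graph $q^\Sigma=O(\tau)$, smooth up to $\tau=0$, because the flow $\sqrt\tau\,\mathcal E$ extends smoothly.

Put $q=q^\Sigma+v$, $s=\tau_1-\tau$ and $\varepsilon=4\tau^2$. The equation is holomorphic in the same jet as before. Up to $O(\tau)$ times the jet, its linearization is $\varepsilon v_{ss}-v_s+v_{\theta\theta}+c(\theta)v$.

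Use the norms above with suprema over the whole interval, and let $\kappa$ run through the eigenvalues of $1-\partial_\theta^2$. The proof of Lemma 1 gives a bounded inverse of $\mathcal P$, with $v(0)$ prescribed and each $G_k$ bounded. On functions with $v(0)=0$, the linearization differs from $\mathcal P$ by $O(\tau_1)$, since $|v_k|\le\tau_1\sup|\partial_sv_k|$.

For small $\tau_1$, the implicit function theorem therefore gives solutions $E(h)$ on the entire end, holomorphic in the small datum $h=v(0)$. For real $h$ they are $O(\|h\|)$-close to the given end in scale-invariant $C^2$.

## 3. The reduced functional

Fix $\Sigma$ with regular ends, $m$ of them cylindrical. On any surface with bounded $\mathbf H$ and $X^\perp$, integrating $\operatorname{div}(f^2e^{-w}X^\top)$ gives Ecker's inequality
$$\||X|f\|_{L^2}\le C\|f\|_{H^1}. \tag{7}$$
Hence $H^1(\Sigma)$ embeds compactly in $L^2$. So there is a finite-dimensional $\mathcal X\subset C_c^\infty(\Sigma)$ with $-L$ positive on $\mathcal X^\perp$. In particular,
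$$V\in H^1,\quad LV\in\mathcal X,\quad V\perp\mathcal X\quad\Longrightarrow\quad V=0. \tag{8}$$
On the $j$th cylindrical end, cut off the normal Jacobi field corresponding to $J$, obtaining a function $V_j$ on $\Sigma$. Enlarge $\mathcal X$ to contain every $LV_j$, and choose an orthonormal basis $\chi_l$. Then decrease $\tau_1$ so that all $\chi_l$ are supported in $\{\tau>2\tau_1\}$.

Choose $\tau_2<\tau_1$ so close to $\tau_1$ that $L$ has no Dirichlet kernel on the collars $\tau_2\le\tau\le\tau_1$. Parametrize perturbations of the core $\Sigma\cap\{\tau\ge\tau_2\}$ by complex $u\in C^{4,1/2}$, using a transverse coordinate that is analytic in $u$. Take $u$ to be the normal height near the supports of the $\chi_l$, and $u=q-q^\Sigma$ on the collars.

Also tilt the $j$th cylindrical end by $\exp\Theta_j$, where $\Theta_j\in\mathbb C^2$ is an infinitesimal rotation perpendicular to its axis. Cut $\Theta_j$ off between the collar and those supports.

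For given $x$, consider the following system for $\mathbf u=(u,\lambda,\Theta,\alpha)$:
$$\begin{aligned}&\nabla_uF=\textstyle\sum\lambda_l\chi_l,\qquad\langle u,\chi_l\rangle=x_l,\\&q^\Sigma+u=E\quad\text{at $\tau_2$, on every end},\\&(\Pi_0+\Pi_1)(q^\Sigma+u-E)=0\quad\text{at $\tau_1$, on every cylindrical end}.\end{aligned} \tag{9}$$
The datum $h$ of each $E$ is read from $q^\Sigma+u$ at $\tau_1$. Interior elliptic estimates upgrade the estimates on $E$ to every $C^k$ norm at $\tau_2$.

For a small solution, $q^\Sigma+u-E$ vanishes on the boundary of each collar and solves a linear equation close to the Jacobi equation. It therefore vanishes, and the pieces form a single complex surface.

### 3.1. Coordinates

First replace $E$ on the cylindrical ends by $E_\infty(h)+\alpha_jJ(h)$. The resulting *model system* is holomorphic. Its derivative at $0$ has index zero: modulo compact operators, it is an elliptic Dirichlet problem with equally many additional scalar unknowns and equations.

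An element of the kernel glues to a normal field $V$ of polynomial growth, and $V=0$ by (8). On a cylindrical end, the variations of $\alpha$, $\Theta$ and $h$ change $q$ at the distinct orders $1$, $\tau^{1/2}$ and $O(\tau)$. So the variations of $\alpha$ and $\Theta$ vanish, and then so do those of $u$ and $\lambda$.

The model system thus has a holomorphic solution $\mathbf u_0(x)$ near $0$. Call its $\alpha$-component $a(x)$. By (8), each $V_j$ is a linearized solution, so $da(0)$ is onto. Choose real-analytic coordinates $x=(a,y)$ centred at $0$.

For real $y$, the solution $\mathbf u_0(0,y)$ is a complete surface $\Sigma_y$, with the same numbers of ends of each type as $\Sigma_0=\Sigma$. It has $\phi=O(|y|)$, supported in a fixed compact set. Interior estimates [EH] and disjointness of the links give uniform bounds on all derivatives of its curvature and on its normal injectivity radius.

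### 3.2. Finite contours

Return to (9). On each cylindrical end fix $p_j$, and either fix $W_j=1/(4\tau_{e,j})$ or fix $\eta_j$ in the relation
$$\tau_{e,j}=-(1+\eta_j)\alpha_j. \tag{10}$$
Suppose that $|\tau_{e,j}|\asymp1/T_*$ and $(\tau_{e,j},\alpha_j)\in\Omega$ whenever $|\alpha_j-a_j|<c/T_*$.

By Lemma 3(1), the system differs from the model by $O(T_*^{-1.3})$ on the $c/T_*$-ball about $\mathbf u_0(x)$. The derivatives differ by $O(T_*^{-0.3})$ on the half ball. For large $T_*$, the system is therefore uniformly bi-Lipschitz on the half ball, and has a unique solution there:
$$\mathbf u=\mathbf u_0(x)+O(T_*^{-1.3}). \tag{11}$$
It is holomorphic in all parameters and real for real parameters.

Let $F$ be the Gaussian area of this surface, integrated along the contours. The first variation formula is an algebraic identity and holds for complex surfaces. It gives
$$dF=\sum\lambda_l\,dx_l+\sum_{j=1}^m e^{-W_j}\,\overline{\ell^{-1}\big((S+q_\theta^2/S)\,dW_j-q_\tau\,\delta q\big)} . \tag{12}$$
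The last terms are evaluated at the endpoints, with
$$\delta q=d[q(\tau_{e,j},\theta)]+O(|q_{e,j}|^{1/2}|d\Theta_j|).$$
On slightly smaller parameter domains, Cauchy's estimates bound them by $T_*^C\max_j|e^{-W_j}|$.

Let $F_W(x)$ be the value for $p_j=0$ and $W_j=W$ real. For every $\delta>0$ and large $W$, it is holomorphic on $\{4W\max|a_j|<1-\delta,\ |y|<c\}$. By (12), on the common domain,
$$|F_{W+1}-F_W|\le W^Ce^{-W},\qquad|\nabla F_W|\le C|\lambda|+W^Ce^{-W}. \tag{13}$$

By Cauchy's estimates and telescoping, each derivative of $F_W$ is bounded uniformly in $W$ on smaller domains. The Taylor coefficients in $a$ converge to those of a formal series $\hat F$. Its coefficients are holomorphic in $y$, and $\hat F(0)=F(\Sigma)$. If $\tilde F$ is the truncation of $\hat F$ at degree $2N$ in $a$, then for $|a|\le1/(16W)$,
$$|F_W-\tilde F|+|\nabla F_W-\nabla\tilde F|\le C|a|^{2N}+W^Ce^{-W}. \tag{14}$$

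## 4. Cylindrical ends persist

**Proposition 4.** *If a real formal curve $x(\sigma)=(a(\sigma),y(\sigma))$ with $x(0)=0$ satisfies $\nabla\hat F(x(\sigma))=0$, then $a(\sigma)=0$.*

Suppose not. After rescaling $\sigma$ and choosing a sign, we can write
$$\frac1{4T}=\pm\sigma^n,\qquad a(\sigma)=\frac{b+O(\sigma)}{4T},\qquad\min b_j=-1,\quad\max|b_j|=1 .$$
Put $\mathcal J=\{j:b_j=-1\}$. Let $\delta>0$ be small; it is fixed in §4.2.

### 4.1. Realizing the formal curve

A *tower* is a sequence $(f_W)_{W\ge W_0}$ of bounded holomorphic functions, real at real points, with $|f_{W+1}-f_W|\le W^Ce^{-W}$. Their domains are $\{4W|\sigma|^n<\varrho\}\times B$, for some $\varrho>1-\delta$ and some ball $B$ about $Z=0$. The Taylor coefficients converge to those of a series $\hat f\in\mathbb R[[\sigma,Z]]$.

These series form a ring $\mathcal T$ closed under $\partial_Z$. It is closed under division by $\sigma$ whenever this is formally possible: use $(f_W-f_W|_{\sigma=0})/\sigma$.

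The derivatives of a tower are uniformly bounded, and the $\sigma$-discs shrink to a point. Hence we may substitute for $Z$ a tower $Z_W(\sigma)$ with $\hat Z(0)=0$. For the same reason, if $\hat\Psi(0)=0$ and $\partial_Z\hat\Psi(0)$ is invertible, the implicit solutions of $\Psi_W(\sigma,Z)=0$ form a tower.

**Lemma 5.** *If a tower $f_W(\sigma)$ has $\hat f=0$, then $|f_W|\le W^Ce^{-W}$ for $W\le(1-\delta)|T|$.*

*Proof.* Let $R_W$ be the radius of the $W$th disc, and set $f_{W_0-1}=0$. The $k$th coefficient of $f_V-f_{V-1}$, multiplied by $R_W^k$, is at most $CV^Ce^{-V}(V/W)^{k/n}$. To bound the $k$th coefficient of $f_W$, sum over $V>W$ if $k/n\le W$, and over $V\le W$ otherwise. In both cases the sum is at most
$$C\sum_VV^Ce^{-V}(V/W)^W\le W^{C'}e^{-W}.$$
Now sum the Taylor series on the smaller disc. ∎

**Lemma 6.** *If elements of $\mathcal T$ vanish on a real formal curve $Z(\sigma)$ with $Z(0)=0$, they vanish on such a curve that comes from a tower.*

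*Proof.* Let $\mathfrak p\subset\mathcal T$ be the ideal of all series vanishing on the curve. Choose $g=(g_1,\dots,g_k)$ in $\mathfrak p$, with $k$ maximal, whose $Z$-gradients along the curve are independent over $\mathbb R((\sigma))$. Split $Z=(Z',Z'')$ so that $\det\partial_{Z'}g$ has the least order $\nu$ along the curve among the maximal minors.

Let $Z_*$ be the Taylor polynomial of the curve of degree $\nu+1$, and substitute $Z=Z_*+\sigma^{\nu+1}V$. Taylor expansion about the curve and Cramer's rule show that
$$\Psi(\sigma,V)=\sigma^{-2\nu-1}\operatorname{adj}\big(\partial_{Z'}g(\sigma,Z_*)\big)\,g(\sigma,Z_*+\sigma^{\nu+1}V)$$
is a power series, with $\Psi(0)=0$ and $\partial_{V'}\Psi(0)$ invertible. Its components lie in $\mathcal T$. Its zero set is a formal graph $V'=\varphi(\sigma,V'')$ containing the curve.

For $f\in\mathfrak p$, maximality gives $\det\partial(g,f)/\partial(Z',Z''_l)\in\mathfrak p$. On the graph, this determinant is the $V''_l$-derivative of the restriction of $f$, times a factor that is nonzero along the curve. By induction, all these restrictions vanish to every order in $V''-V''(\sigma)$. So $\mathfrak p$ vanishes on the graph. Take $V''=0$ and solve for $V'$ by a tower. ∎

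Apply Lemma 6 to $\nabla F_W$, in the variables $Z=(4Ta-b,y)$. Along the resulting formal curve $\hat F$ is constant. By Lemma 5 we obtain a tower $x_W(\sigma)$, with $4Ta\to b$ and $y\to0$ uniformly, such that
$$|F_W(x_W)-F(\Sigma)|+|\nabla F_W(x_W)|\le W^Ce^{-W}\quad\text{for }W\le(1-\delta)|T|. \tag{15}$$

### 4.2. An upper bound for the jump

Let $\vartheta=17\pi/32$. Fix small $\eta_0,c_1>0$, and then a much smaller $r_0>0$. Put $\eta^\pm=\eta_0e^{\pm i\vartheta}$.

Let $T_*\to\infty$. Write $T=T_*\xi$ with $|\xi-1|<r_0$, choose a branch of $\sigma$, and set $x=x_{\lfloor0.9T_*\rfloor}(\sigma)$. Define holomorphic functions $g^\pm(\xi)=F-F(\Sigma)$ by solving (9) at $x$ with $p_j=0$ and
$$W_j=\frac T{1+\eta^\pm}\ \ (j\in\mathcal J),\qquad W_j=(1+c_1)T_*\ \ (j\notin\mathcal J).$$
These endpoints are allowed in §3.2, and all satisfy $\operatorname{Re}W_j\ge|T|+cT_*$.

Put $W'=\lfloor(1-\delta)|T|\rfloor$. Since $|x-x_{W'}|\le T_*^Ce^{-0.9T_*}$, Taylor's formula and both estimates in (15) give
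$$|F_{W'}(x)-F(\Sigma)|\le T_*^Ce^{-W'}.$$

Now move the endpoints from $W'$ to the values above, using (12). For $j\notin\mathcal J$ move along the real axis. For $j\in\mathcal J$ write $W_j=T/(1+\eta)$, so that $q_e=(\eta+o(1))/(4T)$. Any path in $\{|\eta|\le2\eta_0,\ |\arg\eta|\le\vartheta\}$ that stays away from $0$ is allowed.

The starting point $\eta'=T/W'-1$ lies in this set, and $\operatorname{Im}\eta'$ has the sign of $\operatorname{Im}\xi$. The superlevel sets of $\operatorname{Re}W_j$ are discs in the $\eta$-plane. Hence the polygon from $\eta'$ through $\delta$ to $\eta^\pm$ has $\operatorname{Re}W_j\ge(1-\delta)\operatorname{Re}T-1$. If $\pm\operatorname{Im}\xi\ge0$, the direct segment to $\eta^\pm$ is allowed, and on it $\operatorname{Re}W_j\ge W'$.

Consequently, for large $T_*$, the subharmonic function $T_*^{-1}\log|g^\pm|+\operatorname{Re}\xi$ is at most $2\delta$ on the disc. On one half of the disc it is at most $2\delta-(|\xi|-\operatorname{Re}\xi)$. By the two-constants theorem it is at most $2\delta-2c_2$ for $|\xi-1|\le r_0/2$, with $c_2>0$ independent of $\delta$. Fix $\delta<c_2/2$. Then
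$$|g^+(\xi)-g^-(\xi)|\le2e^{-T_*(\operatorname{Re}\xi+c_2)}\qquad(|\xi-1|\le r_0/2). \tag{16}$$
We will contradict this by computing the jump.

### 4.3. The equation at the tip

The following is the equation of rotationally symmetric translators, with $z$ equal to half the squared radius.

**Lemma 7.** *The equation*
$$2zPP'=P^2+(1-P)(2z+P^2) \tag{17}$$
*has holomorphic solutions $P^\pm=1+\frac1{2z}+O(z^{-2})$ for large $|z|$ with $\pm\operatorname{Im}z\ge0$. They satisfy $P^+(K)\ne P^-(K)$ for all large real $K$.*

*Proof.* For $Y=P-1$ the equation reads
$$Y'+Y=\frac{Y^2}{1+Y}+\frac{1-Y^2}{2z}.$$
Invert $\partial_z+1$ by integrating from infinity along the ray $z+e^{\pm3\pi i/4}\mathbb R_+$. Work on the set of $z$ whose ray avoids a fixed large disc. We obtain a contraction in the norm $\sup|zY|$, and its fixed point has the stated expansion.

The two domains cover a punctured neighbourhood of infinity, and their intersection there has two components. On the left component the solutions agree, because their difference is bounded and solves $D'=(-1+O(1/z))D$.

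If they agreed at $K$, they would define a bounded single-valued function near infinity. Then $B=1-1/P$ would be a convergent series $\sum_{k\ge1}B_k\zeta^k$ in $\zeta=1/(2z)$. But (17) becomes
$$B=\zeta(1-B)^{-2}\Big(1+2\sum_{k\ge1}(k-1)B_k\zeta^k\Big).$$
Thus all $B_k\ge0$, $B_2=2$, and $B_{k+1}\ge2(k-1)B_k$. The series diverges. ∎

### 4.4. Computing the jump

Take $T_*=100^{i+1}$ and $\tau_*=\tau_{*,i}=1/(4\cdot100^i)$. Let $\alpha_j^i(\sigma)$ and $\Theta^i_j(\sigma)$ be the components of the solution defining $F_{100^i}(x_{100^i}(\sigma))$. They are holomorphic for $|\sigma|^n<\tau_*/2$ and real for real $\sigma$.

By Lemma 3(2), each solution considered below solves that reference system up to $O(\tau_*^{2.1})$, once $\alpha$ is replaced by $\alpha_*$. The bi-Lipschitz property gives
$$\alpha_j+U(\alpha_j,\tau_{e,j},p_j)=\alpha^i_j+O(\tau_*^{2.1}),\qquad\Theta_j=\Theta_j^i+O(\tau_*^{2.1}). \tag{18}$$

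Fix $\xi$ and a large $K$. We pass from $g^-$ to $g^+$ by moving the ends $j\in\mathcal J$ one at a time. For the moving end use (10) with $\eta_j=z/T$. Put $\omega_j=-1/(4\alpha_j)=T(1+o(1))$, so that
$$W_j=\frac{\omega_j}{1+z/T},\qquad q_e=\frac z{4T\omega_j}.$$
By uniqueness in (11), the initial and final solutions have this form, with $z=T(\eta^\mp+o(1))$.

Put $p^\pm(z)=z(P^\pm(z)-1)=\frac12+O(1/z)$. We use the following path in $(z,p)$.

1. Change $p$ from $0$ to $p^-(z)$. Keeping $p=p^-(z)$, move radially to $|z|=K$ and along that circle to $z=K$.
2. At $z=K$, move $p$ linearly from $p^-(K)$ to $p^+(K)$.
3. Leave in the same way through the upper half-plane with $p=p^+(z)$, and finally return $p$ to $0$.

Let $\omega_j^\circ$ be the value of $\omega_j$ at the start of step 2.

At fixed $(z,p)$, Cauchy's estimate bounds the $\alpha$-derivative of $U$ in (18) by $O(\tau_*^{0.9})$. Thus (18) and Lemma 3(3) give
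$$|z\partial_z\omega_j|+|\partial_p\omega_j|\le C,\qquad|z\partial_z\Theta_j|+|\partial_p\Theta_j|\le C\tau_*^{2.1}, \tag{19}$$
with $C$ independent of $K$. Since $U$ is the same function for all ends, we also get
$$\omega_j^\circ-\omega_k^\circ=(1+o(1))\,4T^2(\alpha_j^i-\alpha_k^i)+o(1). \tag{20}$$

Integrate (12) along the path. The other ends, and the first and last changes of $p$, contribute exponentially less than $e^{-\omega_j^\circ}$. By (19), $\operatorname{Re}(W_j-\omega_j^\circ)\ge c|z|-C_K$. On the two rays, (19) and Cauchy's estimates bound the remaining term by $C|T|^{-1}|z|^{1/2}|e^{-W_j}||dz|$. So the tails are uniformly small relative to $e^{-\omega_j^\circ}/T$.

For bounded $z$, the nonsymmetric part of $v$ at the endpoint tends to zero by (6), as do its parameter derivatives. With $P=1+p/z$, formula (12) becomes
$$2Te^{W_j}dF=\frac{2z\,dW_j-P\,dz}{\sqrt{2z+P^2}}+o(1).$$
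Integrating by parts against $e^{-W_j}$ replaces the main term by
$$d\frac{2z}{\sqrt{2z+P^2}}-\frac{P\,dz}{\sqrt{2z+P^2}}=\frac{[P^2+(1-P)(2z+P^2)]\,dz-2zP\,dP}{(2z+P^2)^{3/2}} .$$
By (17), this form vanishes except in step 2. There $W_j=\omega_j^\circ-K+O(1/K)+o(1)$, by (19). Hence
$$g^+-g^-=\frac{c_K}{T}\sum_{j\in\mathcal J}e^{-\omega_j^\circ}\big(1+O(1/K)+o(1)\big), \tag{21}$$
where
$$c_K=-\frac{e^K\big(P^+(K)-P^-(K)\big)}{2\sqrt{2K}}\ne0 .$$
Here $o(1)$ refers to $i\to\infty$ with $K$ fixed.

### 4.5. The ends do not cancel

For $j,k\in\mathcal J$ and $|\hat\sigma|^n<1/2$, put
$$f_i^{jk}(\hat\sigma)=\tau_{*,i}^{-2}(\alpha_j^i-\alpha_k^i)(\tau_{*,i}^{1/n}\hat\sigma),\qquad M_i^{jk}=1+\sup|f_i^{jk}| .$$
Apply (18) to the next reference solution. Uniformly in $\hat\sigma$,
$$f^{jk}_{i+1}(\hat\sigma)=10^4(1+o(1))f_i^{jk}(100^{-1/n}\hat\sigma)+o(1). \tag{22}$$
Thus $M^{jk}_{i+1}\le CM^{jk}_i$. The product of the $M_i^{jk}$ over all pairs is at least $1$, so it cannot halve at every large step. Along a subsequence, therefore, $M^{jk}_{i+1}\ge cM^{jk}_i$ for all pairs.

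Pass to a further subsequence on which each $M_i^{jk}$ is bounded or tends to infinity. Write $j\sim k$ in the bounded case. By normal families, we may assume the following on the punctured disc.

- If $j\sim k$, then $f_i^{jk}/(4\hat\sigma^{2n})$ converges to a holomorphic function $H_{jk}$.
- Otherwise $f_i^{jk}/(4\hat\sigma^{2n}M_i^{jk})$ converges to a holomorphic function $H_{jk}$, which is not identically zero by (22).

Every $H_{jk}$ is real on the real axis. So $\sum_{k\sim j}e^{H_{jk}}$ is positive there, and is not identically zero. For $j\not\sim k$, reality also shows that $\operatorname{Re}H_{jk}\not\equiv0$. Choose $\xi$ with $|\xi-1|<r_0/2$ such that none of these functions vanishes at the corresponding $\hat\sigma$. Then choose $K$ large.

Along a further subsequence a fixed $j$ minimizes $\operatorname{Re}\omega_j^\circ$. By (20), $\omega_j^\circ-\omega_k^\circ\to H_{jk}$ for $k\sim j$, and $\operatorname{Re}(\omega_k^\circ-\omega_j^\circ)\to+\infty$ otherwise. Thus (21) gives
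$$|g^+-g^-|\ge cT_*^{-1}|e^{-\omega_j^\circ}|=e^{-T_*(\operatorname{Re}\xi+o(1))}.$$
This contradicts (16) and proves Proposition 4. ∎

**Corollary 8.** *There are $N$ and $\theta_0\in(0,1)$ such that the truncation $\tilde F$ in (14) satisfies, for small real $x$,*
$$|a|^N\le|\nabla\tilde F|,\qquad|\tilde F-F(\Sigma)|\le C|\nabla\tilde F|^{1+\theta_0}.$$

*Proof.* We use the real Nullstellensatz for formal series [R, Chapter IV]. It says that if $f\in\mathbb R[[x]]$ vanishes on every real formal curve through $0$ on which an ideal vanishes, then some $f^{2k}+\sum g_l^2$ lies in that ideal.

By Proposition 4, some $|a|^{4k}+\sum g_l^2$ lies in the ideal generated by $\nabla\hat F$. Take $N=4k+1$. If the first inequality failed arbitrarily near $0$, curve selection would give an analytic arc on which $|\nabla\tilde F|<|a|^N$. On this arc $\nabla\hat F$ has order at least $N\operatorname{ord}a$, while the sum of squares has order at most $4k\operatorname{ord}a$. This is impossible.

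The second inequality is the classical Łojasiewicz inequality for the analytic function $\tilde F$. ∎

## 5. Convergence of the flow

Throughout, area ratios are at most $\Lambda$. Say that $M$ is *$(\beta,R)$-close in $C^k$* to a surface if, in $B_R$, it is a multiplicity-one normal graph over that surface with $C^k$ norm at most $\beta$. For a time slice we also require the flow to be smooth there. If $M$ is the graph of $u$ near the supports of the $\chi_l$, put $x(M)=(\langle u,\chi_l\rangle)_l$.

**Lemma 9.** *There is $\beta_0>0$ with the following property. Let $|y|\le\beta_0$ and $R\ge1/\beta_0$. Suppose $M$ is $(\beta_0,R)$-close in $C^2$ to $\Sigma_y$, and $x(M)=(a,y')$ is within $R^{-3}$ of $(0,y)$. If*
$$\|\phi\|_{L^2(M\cap B_R)}+e^{-R^2/10}\le d\le\beta_0,$$
*then $|a|^N\le Cd$ and $|F(M)-F(\Sigma)|\le Cd^{1+\theta_0}$. Moreover, $M$ is $(o(1),\sqrt{|\log d|})$-close in $C^1$ to $\Sigma_{y'}$ as $d\to0$.*

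*Proof.* Let $W=\lceil100R^2\rceil$. Let $\Sigma'$ be the real surface defining $F_W(x(M))$, with multiplier $\lambda$. By (11), its parameters differ from those of $\Sigma_y$ and $\Sigma_{y'}$ by $O(R^{-2.6})$. Lemma 3(1), §2.4 and interior estimates show that, on $B_{R+1}$, it is $o(1)$-close to both in $C^4$ as $R\to\infty$.

Write $M$ as the graph of $V$ over $\Sigma'\cap B_{R-1}$. Then $|V|_{C^2}\le\beta$, where $\beta\to0$ with $\beta_0$. Let $\nu_M,\nu'$ be the unit normals. The graph equation for the scalar shrinker quantities is
$$\frac{\phi_M}{\nu_M\cdot\nu'}=\phi_{\Sigma'}+L_{\Sigma'}V+Q,\qquad|Q|\le C\beta\big((1+|X|)|V|+|\nabla V|\big). \tag{23}$$
For the term involving $X$, this follows from the identity
$$\frac{(X+V\nu')\cdot\nu_M}{\nu_M\cdot\nu'}=X\cdot\nu'+V-X\cdot(1-VA)^{-1}\nabla V.$$

Let $\zeta$ cut off between radii $R-3$ and $R-2$. Testing (23) with $\zeta^2V$ and using (7) gives
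$$\|\zeta V\|_{H^1}\le C(\|\zeta V\|_{L^2}+|\lambda|+d). \tag{24}$$
We claim that $\|\zeta V\|_{H^1}+|\lambda|\le Cd$ for small $\beta_0$. Otherwise take a sequence with $\beta_0\to0$ on which the ratio of the left side to $d$ tends to infinity, and normalize the left side to $1$. By (7), a subsequence converges strongly in $L^2$, with no loss at infinity. By (23) and $x(M)=x(\Sigma')$, the limit satisfies the hypotheses of (8). So it vanishes, and then so does the limiting multiplier. This contradicts (24).

Expand the Gaussian area of the graph of $\zeta V$, using that $X^\perp$ is bounded on $\Sigma'$. The first variation is $O(|\lambda|\|\zeta V\|_{L^2})$ and the remainder is $O(\|\zeta V\|_{H^1}^2)$. The tails are $O(R^Ce^{-(R-4)^2/4})$. Thus $|F(M)-F_W(x(M))|\le Cd^2$.

By (13), (14) and Corollary 8,
$$|a|^N\le|\nabla\tilde F|\le C(d+|a|^{2N}).$$
Hence $|a|^N+|\nabla\tilde F|\le Cd$. The estimate for $F(M)$ follows from (14) and Corollary 8.

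Finally, on the ball of radius $\sqrt{|\log d|}+2$, the unweighted $L^2$ norm of $V$ is $O(d^{3/4})$. Interpolating with the $C^2$ bound gives the last assertion. ∎

**Lemma 10.** *There is $\beta_1\in(0,\beta_0)$ with the following property. Let $|y|\le\beta_1$ and $R\ge1/\beta_1$. If a unit-regular rescaled flow is $(\beta_1,R)$-close in $C^1$ to $\Sigma_y$ at time $t_0$, then it is $(\beta_0,\frac12e^{t/2}R)$-close in $C^2$ to $\Sigma_y$ at time $t_0+t$, for $1\le t\le7$.*

*Proof.* Suppose this fails along a sequence with $\beta_1\to0$. Undo the rescaling so that $t_0$ corresponds to time $-1$. The points of failure lie in $B_{R/2}$; translate them to the origin.

A subsequence of the translated families $\sqrt{-t'}\,\Sigma_y$ converges to a smooth embedded mean curvature flow, possibly empty, of bounded geometry on $[-1,-e^{-8}]$. The translated Brakke flows subconverge to a unit-regular flow with the same initial surface.

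The two limits agree by the usual continuation argument. Pseudolocality [INS, Theorem 1.5] keeps the flows graphical for a definite further time, and smooth flows of bounded curvature are unique [CY]. Local regularity [Wh] then makes the convergence smooth after time $-1$, a contradiction. ∎

**Proof of Theorem A.** By Huisken's monotonicity formula, $f(t)=F(M_t)-F(\Sigma)$ decreases to $0$, and $\int_t^\infty\|\phi\|_{L^2}^2\le f(t)$. We construct times $t_i$ and numbers $0<d_i\le d_0$ such that, with $x(M_{t_i})=(a_i,y_i)$,
$$|y_i|\le\beta_1,\quad|a_i|^N\le Cd_i,\quad M_{t_i}\text{ is }(\beta_1,\sqrt{|\log d_i|})\text{-close in }C^1\text{ to }\Sigma_{y_i}. \tag{25}$$
Fix $d_0$ small. Since $\Sigma$ is a tangent flow, we can choose $t_0$ so that (25) holds, $|y_0|\le d_0$, $f(t_0)\le d_0^4$, and the flow is graphical over the core on $[t_0,t_0+1]$.

Given (25), put
$$\epsilon_i^2=\int_{t_i}^{t_i+6}\|\phi\|_{L^2}^2,\qquad R^2=20|\log(d_i+\epsilon_i)|,\qquad d_{i+1}=\epsilon_i+(d_i+\epsilon_i)^2\le d_0 .$$
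Choose $t_{i+1}\in[t_i+5,t_i+6]$ at which $\|\phi\|_{L^2}\le\epsilon_i$. Since $\frac12e^{5/2}>\sqrt{20}$, Lemma 10 shows that $M_{t_{i+1}}$ is $(\beta_0,R)$-close in $C^2$ to $\Sigma_{y_i}$.

The flow stays graphical over the core, so $|\frac d{dt}x(M_t)|\le C\|\phi\|_{L^2}$. Hence
$$|x(M_{t_{i+1}})-(0,y_i)|\le C(\epsilon_i+d_i^{1/N})\le R^{-3}.$$
Lemma 9 gives $f(t_{i+1})\le Cd_{i+1}^{1+\theta_0}$. It also gives (25) for $i+1$, except for the bound on $y_{i+1}$.

To obtain that bound, let $\mathsf S_i=\sum_{l\ge i}d_l^2$, summed over the indices constructed so far. We have $d_{l+1}^2\le8\epsilon_l^2+d_l^2/2$ and $\sum_{l\ge i}\epsilon_l^2\le2f(t_i)$. Thus, for $i\ge1$,
$$\mathsf S_i\le2d_i^2+32f(t_i)\le Cd_i^{1+\theta_0}. \tag{26}$$
Put $\gamma=\theta_0/(1+\theta_0)$. By (26) and concavity,
$$d_i=(\mathsf S_i-\mathsf S_{i+1})/d_i\le C(\mathsf S_i^\gamma-\mathsf S_{i+1}^\gamma).$$
So $\sum\epsilon_i\le\sum_{i\ge1}d_i\le Cd_0^{\theta_0}$. The total displacement of $y$ is therefore small, and the construction continues forever.

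For the infinite sums, (26) gives $\mathsf S_i-\mathsf S_{i+1}\ge c\,\mathsf S_i^{2/(1+\theta_0)}$. Hence $\mathsf S_i\le Ci^{-(1+\theta_0)/(1-\theta_0)}$, and
$$\int_t^\infty\|\phi\|_{L^2}\le Ct^{-\theta_0/(1-\theta_0)} .$$
Since $d_i\to0$, the flow is eventually smooth, with uniformly bounded geometry, on every compact set. Its normal speed is $\phi$, so it converges, and the limit must be $\Sigma$. The last estimate bounds the local $L^2$ norm of its height over $\Sigma$. Interpolation gives the stated $C^k$ rate. The final assertion of Theorem A follows from [BK]. ∎

**Proof of Theorem B.** Shrinkers in this class have finite topology [SW], and the class is compact in $C^\infty_{\rm loc}$ [CM1]. Each end is conical or cylindrical [Wa]. We first check that the links are disjoint.

If two links met at $\mathbf v$, the limits of the two ends under translation along $\mathbf v$ could not cross. They would be the same plane or the same cylinder. In the first case, the flows of the two ends would first touch at $(\mathbf v,0)$, contrary to the strong maximum principle.

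In the second case, the difference $D>0$ of their functions $v$ is bounded. By (2), it solves a linear elliptic equation whose operator sends $e^{cs}$ to $(1-c+o(1))e^{cs}$. The maximum principle, applied to $(D-\delta e^{s/2})e^{-2s}$ for large $s$ and small $\delta$, gives $D\ge\delta e^{s/2}$. This is again a contradiction.

So every $\Sigma$ in the class has regular ends. If $M$ is a sufficiently close member, apply the iteration above to the constant flow $M_t=M$. Then $\epsilon_i=0$, $y_i=y$ is constant, and $d_{i+1}=d_i^2\to0$. Lemma 9 gives $M=\Sigma_y$ and $F(M)=F(\Sigma)$. This proves local constancy, and the consequences follow from compactness. ∎
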